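\documentclass[reqno,12pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}_p}
\newcommand{\Fb}{\overline{\F}_p}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\UU}{\mathscr{U}}
\newcommand{\TT}{\mathscr{T}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\rk}{\operatorname{rk}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Homology growth of the mapping class group]{Homology growth of the mapping class group in all characteristics}
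\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Betti numbers of every sufficiently deep finite index subgroup of the mapping class group $\Gamma_g$, over every field, are negligible compared with the index, except in the middle degree $3g-3$. The proof rests on Scholze's description of the Siegel tower and on an estimate for sheaves supported on the graph of Frobenius.
\end{abstract}

\maketitle

\section{Introduction}

Fix a closed oriented surface of genus $g\geq2$ with $n$ marked points. Write $\Gamma_g^n$ for its pure mapping class group, and $\Gamma_g=\Gamma_g^0$. This is the orbifold fundamental group of the moduli space of $n$-pointed curves, which has complex dimension $d=3g-3+n$. For a group $\Lambda$ and a field $F$ put $b_i(\Lambda;F)=\dim_FH_i(\Lambda;F)$.

In degrees that are small compared with $g$, the homology of $\Gamma_g$ is known over every field. Madsen and Weiss \cite{MW} identified it with the homology of an infinite loop space, and Galatius \cite{Ga} carried out the calculation in positive characteristic. But this is a very small part of the whole: the Euler characteristic $\chi(\Gamma_g)=B_{2g}/(4g(g-1))$ grows faster than exponentially \cite{HZ}. One would like to know in which degrees the rest of the homology lies.

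\subsection{The theorem of Gromov and McMullen}

Over $\Q$ there is a complete answer for subgroups of large index. McMullen \cite{Mc} proved that moduli space is K\"ahler hyperbolic, so by Gromov's theorem \cite{Gr} its $L^2$-cohomology is concentrated in degree $d$. By L\"uck approximation \cite{Lu}, the ratio $b_i(\Lambda;\Q)/[\Gamma_g^n:\Lambda]$ therefore tends to zero for $i\neq d$, along any chain of finite index normal subgroups with trivial intersection.

This argument is analytic and says nothing about finite fields. In fact Avramidi, Okun and Schreve \cite{AOS1} have constructed closed aspherical manifolds whose mod $p$ Betti numbers grow linearly outside the middle degree. For $\Gamma_g$, Abert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} proved sublinear growth over every field in degrees $i\leq2g-2$. The virtual cohomological dimension is $4g-5$ \cite{Ha}, so their theorem leaves the degrees $2g-1\leq i\leq4g-5$.

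A second group of results concerns $\F_p$-coefficients in a fixed tower of covers of level $p^m$. Scholze \cite{Sch} showed that the compactly supported cohomology of Siegel varieties vanishes above the middle degree in the limit over such a tower. Reinecke \cite{Re} extended this to constructible coefficients and applied it to the moduli space of curves; see also \cite{HJ}. Iwasawa theory, as in \cite{CE}, turns vanishing of this kind into growth estimates. The constants depend on the subgroup at the bottom of the tower, and the method does not control further covers of degree prime to $p$, or other positive characteristics.

Here we treat all degrees, all fields and all sufficiently deep subgroups at once.

\subsection{Outline and statement of results}

\begin{thm}\label{thm:main}
Let $\Gamma=\Gamma_g^n$ with $g\geq2$, and let $d=3g-3+n$. For every $\delta>0$ there is a finite index subgroup $\Lambda_0\subseteq\Gamma$ such that, for every finite index subgroup $\Lambda\subseteq\Lambda_0$ and every field $F$,
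\[
\frac{b_i(\Lambda;F)}{[\Gamma:\Lambda]}\leq\delta\quad(i\neq d),
\qquad
\left|\frac{b_d(\Lambda;F)}{[\Gamma:\Lambda]}-|\chi(\Gamma)|\right|\leq\delta .
\]
\end{thm}

Thus the normalised Betti numbers converge along the directed set of all finite index subgroups, to a limit which is independent of the field. In the language of \cite{AOS2}, the upper and lower homology growth of $\Gamma$ agree in every characteristic and are equal to the $L^2$-Betti numbers. Since $\Lambda_0$ does not depend on $F$, there is an integral consequence.

\begin{cor}\label{cor:int}
For $\Lambda$ as in Theorem~\ref{thm:main}, each group $H_i(\Lambda;\Z)$ with $i\neq d$, and the torsion subgroup of $H_d(\Lambda;\Z)$, can be generated by at most $\delta[\Gamma:\Lambda]$ elements.
\end{cor}

In the range $i\leq2g-2$ the result of \cite{ABFG} is stronger in two respects: it applies to all Farber sequences, and it bounds the order of the torsion. We prove neither of these in the larger range.

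Below the middle degree there is an explicit rate. Let $\Gamma_g[\nu]$ denote the kernel of $\Gamma_g\to\mathrm{Sp}_{2g}(\Z/\nu)$.

\begin{thm}\label{thm:rate}
Let $g\geq2$ and let $p$ be a prime. There is a constant $C=C(g,p)$ such that
\[
b_i(\Lambda;F)\leq C\,p^{-m(3g-3-i)}\,[\Gamma_g:\Lambda]
\]
for all $i\leq3g-3$, all $m\geq0$, all finite index subgroups $\Lambda\subseteq\Gamma_g[p^m]$ and all fields $F$ of characteristic different from $p$.
\end{thm}

Both theorems are deduced from a general statement about period maps. Let $\mathscr A_h[\nu]$ be the complex moduli space of principally polarised abelian varieties of dimension $h\geq2$ with symplectic level $\nu$ structure, $\nu\geq3$. Its fundamental group is a subgroup of $\mathrm{Sp}_{2h}(\Z)$.

\begin{thm}\label{thm:geom}
Let $Z$ be a connected complex variety of dimension $d$ with a quasi-finite morphism to $\mathscr A_h[\nu]$, and let $p$ be a prime not dividing $\nu$. There is a constant $C$ with the following property. Let $Z'\to Z$ be a connected finite covering such that $\pi_1(Z')$ maps trivially to $\mathrm{Sp}_{2h}(\Z/p^m)$, let $\ell\neq p$ be a prime, and let $L$ be an $\F_\ell$-local system of finite rank on $Z'$. Then for all $i\geq0$,
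\[
\dim H_c^{d+i}(Z';L)\leq C\,p^{-mi}\deg(Z'/Z)\rk L .
\]
\end{thm}

The restriction $\ell\neq p$ is removed in Theorem~\ref{thm:main} by using two different primes $p$. The same device gives the following, which applies for instance to compact Shimura varieties of Hodge type and small enough level.

\begin{cor}\label{cor:compact}
Suppose in addition that $Z$ is smooth and projective. For every $\delta>0$ there is a finite cover $Z_0\to Z$ such that $b_i(Z';F)\leq\delta\deg(Z'/Z)$ for every connected finite cover $Z'$ of $Z_0$, every field $F$ and every $i\neq d$.
\end{cor}

The proof of Theorem~\ref{thm:geom} starts from the weak Lefschetz theorem, which bounds the cohomology in question by that of a hyperplane section. For covers of abelian varieties, Bhatt, Schnell and Scholze \cite{BSS} exploit this by choosing hyperplane sections that are small compared with the cover. We find such sections only after reduction modulo $p$. It follows from \cite{Sch} that the Siegel tower is covered by finitely many $p$-adic charts whose coordinates $y$ acquire, at deep level, approximate $q$-th roots $x$, where $q$ is a large power of $p$. The point is that $x$ and $y$ are both quotients of modular forms of a \emph{fixed} weight. The equation $y=x$ therefore defines a hypersurface of bounded degree. Its reduction $x^q=x$ is a disjoint union of $q$ hyperplane sections, so each of them carries only a fraction $1/q$ of a bounded amount of cohomology. Nothing in this argument depends on the local system, and this is the source of the uniformity.

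We pass to the reduction by means of nearby cycles, which were used on the Siegel tower for a different purpose by Caraiani and Scholze \cite{CS}. Section~\ref{sec:linear} contains the estimates for linear sections, and Section~\ref{sec:roots} constructs the charts. Theorem~\ref{thm:geom} is proved in Section~\ref{sec:covers}, and the last two sections apply it to mapping class groups.

\section{Recollections}

Fix a prime $p$ and an isomorphism $\C\cong\Qb$. We use it to identify complex varieties with varieties over $\Qb$, and singular with \'etale cohomology. Let $O\subseteq\Qb$ be the valuation ring and $\mathfrak m$ its maximal ideal. Until the end of Section~\ref{sec:covers}, $\ell$ is a prime different from $p$. No constant will depend on $\ell$.

\subsection{Semiperverse complexes}

Let $X$ be a variety over $\Qb$ or $\Fb$. By a \emph{complex} on $X$ we mean an object $K$ of $D^b_c(X,\F_\ell)$. Functors are derived and Tate twists are ignored. For $Y\subseteq X$ locally closed we write
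\[
h^i(Y,K)=\dim H^i(Y,K|_Y),\qquad b(Y,K)=\sum_ih^i(Y,K),
\]
and we write $h_c^i$ and $b_c$ for the versions with compact support. An object is \emph{general} if it lies in a dense Zariski open subset of its parameter space, which may depend on the complexes at hand.

The complex $K$ is \emph{semiperverse} if $\dim\operatorname{supp}\HH^s(K)\leq-s$ for all $s$. This condition is preserved by restriction to open subsets, extension by zero and finite direct image. It implies $H_c^i(X,K)=0$ for $i>\dim X$. If $X$ is affine, it implies $H^i(X,K)=0$ for $i>0$, by Artin's theorem \cite[4.1.1]{BBD}. We use the weak Lefschetz theorem in the following form.

\begin{lem}\label{lem:lef}
Let $K$ be semiperverse on $\PP^N$ and let $H$ be a general hyperplane. Then $K|_H[-1]$ is semiperverse, and
\[
h^i(\PP^N,K)\leq h^{i-1}(H,K|_H[-1])\qquad\text{for }i>0 .
\]
\end{lem}

\begin{proof}
The first claim holds because $H$ meets the supports of the $\HH^s(K)$ properly. Let $\iota\colon H\to\PP^N$ be the inclusion. The universal hyperplane is smooth over $\PP^N$, so relative purity and generic base change \cite[1.9]{De} give $\iota^!K\cong\iota^*K[-2]$ for general $H$. As $\PP^N-H$ is affine, the map $H^i(H,\iota^!K)\to H^i(\PP^N,K)$ is onto for $i>0$.
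\end{proof}

\subsection{Nearby cycles}

Let $\mathscr X$ be a scheme of finite presentation over $O$, and let $\jmath$ and $\imath$ be the inclusions of its generic and special fibres. For a complex $K$ on the generic fibre put $\Psi K=\imath^*\jmath_*K$. All data descend to a finite extension of $\Q_p$, so these are the usual geometric nearby cycles. We need the following facts; see \cite[XIII]{SGA7}, \cite[3.2]{De} and \cite[4.4.2]{BBD}.
\begin{enumerate}
\item[(a)] $\Psi K$ is constructible, and it is semiperverse if $K$ is.
\item[(b)] $\Psi$ commutes with proper direct image and smooth inverse image. In particular $K$ and $\Psi K$ have the same cohomology if $\mathscr X$ is proper.
\item[(c)] The stalk of $\Psi K$ at a geometric point is the cohomology, with coefficients in $K$, of the generic fibre of the strict localisation of $\mathscr X$ at that point.
\item[(d)] If $K$ is supported on a closed set $Y$, then $\Psi K$ is supported on the special fibre of the closure of $Y$. The closed points of this fibre are reductions of points of $Y(\Qb)$.
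\end{enumerate}

\subsection{The Siegel tower}

Let $\nu\geq3$ be prime to $p$. Let $\mathfrak S$ be the minimal compactification, over $\Z_p$, of the moduli scheme of principally polarised abelian varieties of dimension $h$ with level $\nu$ structure \cite{FC}. It is flat and projective and carries the ample line bundle $\omega$. The Hasse invariant $\Ha$ is a section of $\omega^{p-1}$ on $\mathfrak S_{\F_p}$.

Put $S=\mathfrak S_{\Qb}$, so that $S(\Qb)=\mathfrak S(O)$. The variety $\mathscr A_h[\nu]$ is an open subset of $S$. For $0\leq\epsilon<1$, let $S(\epsilon)\subseteq S$ be the locus $|\Ha|\geq|p|^\epsilon$.

Let $S_m\to S$ be the finite morphism obtained by adding a full level $p^m$ structure. Away from the boundary it is a principal bundle with group $G_m=\GSp_{2h}(\Z/p^m)$. The group $\GSp_{2h}(\Q_p)$ acts on the tower, and hence on the set $S_\infty=\varprojlim S_m(\Qb)$. More precisely, for each $\gamma$ there is an $e$ such that $\gamma$ induces finite morphisms $S_{m+e}\to S_m$ for all $m$. These pull $\omega$ back to $\omega$.

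A level $p^m$ structure on $A$ singles out a maximal isotropic subgroup $D\subseteq A[p^m]$. Give $A/D$ the level $\nu$ structure which induces the original one on $(A/D)/(A[p^m]/D)\cong A$. Then $A\mapsto A/D$ extends to a finite Hecke morphism
\[
w_m\colon S_m\to S,\qquad w_m^*\omega\cong\omega .
\]

\begin{thm}[\cite{Sch}]\label{thm:scholze}
Let $\epsilon\in\Z[1/p]$ with $0<\epsilon<1/2$. There is a subset $\UU\subseteq S_\infty$ with the following properties.
\begin{enumerate}
\item[(i)] $\UU$ is the preimage of an open and closed subspace $\UU_1$ of the rigid analytic space $w_1^{-1}(S(\epsilon/p))\subseteq S_1$.
\item[(ii)] For $z\in\UU$ and $m\geq1$, the point $w_m(z)$ lies in $S(\epsilon/p^m)$. Its image in $\mathfrak S(O/p^{1-\epsilon})$ is obtained from that of $w_{m+1}(z)$ by applying the Frobenius morphism of $\mathfrak S_{\F_p}$.
\item[(iii)] Finitely many $\GSp_{2h}(\Q_p)$-translates of $\UU$ cover $S_\infty$.
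\end{enumerate}
\end{thm}

The set $\UU$ is the anticanonical locus. By \cite[Theorem 3.2.15]{Sch}, the canonical subgroup defines an open immersion of $S(\epsilon/p^m)$ into the variety of level $\Gamma_0(p^m)$, and this is a section of $w_m$. These immersions form cartesian squares with maps $S(\epsilon/p^{m+1})\to S(\epsilon/p^m)$ which reduce to Frobenius modulo $p^{1-\epsilon}$. This gives (ii), and also (i), since a section of a finite map is closed. Part (iii) is \cite[Lemmas 3.3.10 and 3.3.11]{Sch}, together with the fact that the $\GSp_{2h}(\Z_p)$-translates of $\UU$, of which there are finitely many, cover the preimage of $S(\epsilon)$.

\section{Betti numbers of linear sections}\label{sec:linear}

\subsection{Complexity}

The following invariant is due to Sawin \cite{QST}, who develops a general theory for $\overline{\Q}_\ell$-coefficients. We need only a small part of it, with finite coefficients, and we prove that part directly.

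\begin{defn}
For a complex $K$ on $\PP^n$, let $\beta_j(K)=b(V,K)$, where $V$ is a general linear subspace of codimension $j$. The \emph{complexity} of $K$ is $c(K)=\max_{0\leq j\leq n}\beta_j(K)$.
\end{defn}

This makes sense because the groups $H^*(V,K)$ are the stalks of a complex on the Grassmannian. By induction, Lemma~\ref{lem:lef} gives
\begin{equation}\label{eq:lef}
h^i(\PP^N,K)\leq\beta_i(K)\qquad\text{for $K$ semiperverse and }0\leq i\leq N .
\end{equation}

\begin{lem}\label{lem:curve}
Let $K$ be a complex on $\PP^1$ whose generic stalk has total dimension $r$. Then every stalk has total dimension at most $b(\PP^1,K)+2r$.
\end{lem}

\begin{proof}
Let $r_s$ be the generic rank of $\HH^s=\HH^s(K)$. For a closed point $t$, the kernel of the specialisation map from $\HH^s_t$ to the generic stalk consists of the sections supported at $t$. Hence $\dim\HH^s_t\leq h^0(\PP^1,\HH^s)+r_s$. The only differentials in the hypercohomology spectral sequence are the maps $H^0(\HH^s)\to H^2(\HH^{s-1})$, and the target has dimension at most $r_{s-1}$. So $h^0(\PP^1,\HH^s)\leq h^s(\PP^1,K)+r_{s-1}$. Now sum over $s$.
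\end{proof}

\begin{prop}\label{prop:linear}
For every complex $K$ on $\PP^n$ and every linear subspace $V\subseteq\PP^n$, we have $b(V,K)\leq3^nn!\,c(K)$.
\end{prop}

\begin{proof}
It is enough to show that $c(K|_H)\leq3n\,c(K)$ for every hyperplane $H$. Let $e_j$ be the value of $b(-,K)$ on a general $j$-dimensional subspace of $H$, and put $e_{-1}=0$.

For $0\leq j\leq n-1$, choose a general pair of subspaces $W'\subset W\subseteq\PP^n$ of dimensions $j$ and $j+1$. Then $W\cap H$ and $B=W'\cap H$ are general subspaces of $H$. Let $\widetilde W$ be the blow-up of $W$ along $B$, and let $f\colon\widetilde W\to\PP^1$ be the pencil of hyperplanes of $W$ containing $B$. The blow-up has fibre $\PP^1$ over each point of $B$, so the pullback $\widetilde K$ of $K$ satisfies
\[
b(\PP^1,f_*\widetilde K)=b(\widetilde W,\widetilde K)\leq b(W,K)+b(B,K)\leq c(K)+e_{j-1}.
\]
The pencil contains the general subspace $W'$, so the generic stalk of $f_*\widetilde K$ has total dimension at most $c(K)$. It also contains $W\cap H$. By Lemma~\ref{lem:curve} we get $e_j\leq e_{j-1}+3c(K)$, and hence $e_j\leq3n\,c(K)$.
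\end{proof}

\begin{prop}\label{prop:special}
For a complex $K$ on the generic fibre of $\PP^n_O$, we have $c(\Psi K)\leq c(K)$.
\end{prop}

\begin{proof}
Let $\mathrm{Gr}$ be the Grassmannian over $O$ of subspaces of codimension $j$. Pull $K$ back to the incidence variety and push it forward to the generic fibre of $\mathrm{Gr}$, and call the result $M$. The first map is smooth and the second is proper, so $\Psi M$ is obtained from $\Psi K$ in the same way. Thus $\beta_j(K)$ and $\beta_j(\Psi K)$ are the total dimensions of the generic stalks of $M$ and $\Psi M$.

The strict localisation of $\mathrm{Gr}$ at the generic point of its special fibre is a strictly henselian valuation ring with value group $\Q$. The absolute Galois group $P$ of its fraction field is therefore a pro-$p$ group. Since $\ell\neq p$, the generic stalk of $\HH^s(\Psi M)$ is the space of $P$-invariants in the generic stalk of $\HH^s(M)$. Hence $\beta_j(\Psi K)\leq\beta_j(K)$.
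\end{proof}

\subsection{Sheaves on the graph of Frobenius}

The next theorem is the main technical result. Throughout, $\A^n\subseteq\PP^n$ is the locus where the zeroth coordinate is nonzero.

\begin{thm}\label{thm:frob}
Let $q$ be a power of $p$, and let $K$ be a semiperverse complex on $\PP^n_{\Fb}$. Suppose that $K|_{\A^n}$ is supported on a closed set $Y\subseteq\A^n$, and that there are linear maps $u,v\colon\A^n\to\A^N$ such that $u|_Y$ is finite and
\[
v_t=u_t^q\quad\text{on }Y,\qquad t=1,\dots,N .
\]
Then for all $i\geq0$,
\[
h_c^i(\A^n,K)\leq2\cdot3^nn!\;q^{-i}\,c(K).
\]
\end{thm}

\begin{proof}
Let $K'$ be the extension by zero to $\PP^N$ of $(u|_Y)_*(K|_Y)$. It is semiperverse, and $H_c^i(\A^n,K)=H^i(\PP^N,K')$. We may thus assume $i\leq N$.

Choose a general affine linear map $\lambda=(\lambda_1,\dots,\lambda_i)\colon\A^N\to\A^i$. For each of the finitely many $a\in\F_q^i$, the closure of $\lambda^{-1}(a)$ is a general subspace of codimension $i$ in $\PP^N$. So \eqref{eq:lef} gives
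\begin{equation}\label{eq:slice}
h_c^i(\A^n,K)\leq\beta_i(K')=b_c\bigl(Y\cap(\lambda u)^{-1}(a),K\bigr)\qquad\text{for all }a\in\F_q^i .
\end{equation}

Let $\lambda_s^{(q)}$ be obtained from $\lambda_s$ by raising all coefficients to the $q$-th power. Let $V\subseteq\A^n$ be the affine linear subspace given by
\[
\lambda_s^{(q)}(v)=\lambda_s(u),\qquad s=1,\dots,i .
\]
On $Y$ these equations read $\lambda_s(u)^q=\lambda_s(u)$. Hence $Y\cap V$ is the disjoint union of the $q^i$ closed sets $Y\cap(\lambda u)^{-1}(a)$ with $a\in\F_q^i$. Summing \eqref{eq:slice} over $a$, we get
\[
q^i\,h_c^i(\A^n,K)\leq b_c(V,K)\leq b(\overline V,K)+b(\overline V-V,K).
\]
Both $\overline V$ and $\overline V-V$ are linear subspaces of $\PP^n$, so Proposition~\ref{prop:linear} finishes the proof.
\end{proof}

\section{Approximate roots in the Siegel tower}\label{sec:roots}

For a morphism $f=(f_0:\dots:f_N)\colon X\to\PP^N$ over $\Qb$, put
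\[
U(f)=\{z\in X(\Qb) : |f_t(z)|\leq|f_0(z)|\text{ for all }t\}.
\]
This is the set of points whose image has reduction in $\A^N_{\Fb}$. For $z\in U(f)$ we denote that reduction by $\bar f(z)\in\Fb^N$. Powers of such vectors are taken coordinatewise.

\begin{prop}\label{prop:roots}
There are positive integers $m_0$, $N$, $a$, with $\omega^a$ very ample on $S$, and a finite set of indices $\alpha$, together with morphisms
\[
y_\alpha\colon S_{m_0}\to\PP^N,\qquad x_{\alpha,k}\colon S_{m_0+k}\to\PP^N\quad(k\geq0),
\]
such that:
\begin{enumerate}
\item[(i)] all these morphisms pull $\OO(1)$ back to $\omega^a$;
\item[(ii)] the sets $U(y_\alpha)$ cover $S_{m_0}(\Qb)$;
\item[(iii)] if $z\in S_{m_0+k}(\Qb)$ lies over $U(y_\alpha)$, then $z\in U(x_{\alpha,k})$ and
\[
\bar y_\alpha(z)=\bar x_{\alpha,k}(z)^{p^k}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Choose $j$ so large that, with $\kappa=j(p-1)$, the bundle $\omega^\kappa$ is very ample on $\mathfrak S$ and $\Ha^j$ lifts to a section $E\in H^0(\mathfrak S,\omega^\kappa)$. Let $s_1,\dots,s_r$ be a basis of this $\Z_p$-module. Take a positive $\epsilon\in\Z[1/p]$ with $(j+1)\epsilon<1$, and let $\UU$ be as in Theorem~\ref{thm:scholze}. Choose $\varpi_m\in O$ with $|\varpi_m|=|p|^{j\epsilon/p^m}$ and $\varpi_{m+1}^p=\varpi_m$. Define
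\[
\xi_m=(E:\varpi_ms_1:\dots:\varpi_ms_r)\circ w_m\colon S_m\to\PP^r .
\]
This is a finite morphism with $\xi_m^*\OO(1)\cong\omega^\kappa$. The $s_t$ generate $\omega^\kappa$ on $\mathfrak S$, and $S(\epsilon/p^m)$ is the locus $|E|\geq|\varpi_m|$. Hence $U(\xi_m)$ is the set of points of $w_m^{-1}(S(\epsilon/p^m))$.

We claim that
\begin{equation}\label{eq:root}
\bar\xi_m(z)=\bar\xi_{m+1}(z)^p\qquad\text{for }z\in\UU,\ m\geq1 .
\end{equation}
Trivialise $\omega^\kappa$ over $O$ at the points $w_m(z)$ and $w_{m+1}(z)$. Let $E,s_t\in O$ be the values of our sections at the first point, and $E',s_t'\in O$ those at the second. The sections are defined over $\Z_p$, so by Theorem~\ref{thm:scholze}(ii) we can choose the trivialisations such that
\[
E\equiv E'^p,\qquad s_t\equiv s_t'^p\pmod{p^{1-\epsilon}} .
\]
Since $|E|\geq|\varpi_m|>|p|^{1-\epsilon}$, we have $E/E'^p\equiv1\pmod{\mathfrak m}$. Therefore
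\[
\frac{\varpi_ms_t}{E}-\Bigl(\frac{\varpi_{m+1}s_t'}{E'}\Bigr)^p
=\frac{\varpi_m}{E}\Bigl(s_t-s_t'^p\,\frac{E}{E'^p}\Bigr)\in\mathfrak m ,
\]
which proves \eqref{eq:root}.

Next we add a coordinate which cuts out $\UU_1$. The rigid space underlying $U(\xi_1)$ is affinoid and is finite over the unit polydisc. The regular functions on the affine variety $\xi_1^{-1}(\A^r)$ are dense in its algebra. Approximating $p^{-1}$ times an idempotent, we find a regular function $\varphi$ with $|\varphi|<1$ on $\UU_1$ and $|\varphi|>1$ on the rest of $U(\xi_1)$. Write $\varphi=\sigma/(w_1^*E)^\mu$, where $\mu\geq1$ and $\sigma$ is a section of $\xi_1^*\OO(\mu)$.

Let $\mathrm{ver}$ be the Veronese embedding of $\PP^r$ of degree $\mu$, with the $\mu$-th power of the zeroth coordinate listed first. Put
\[
y=(\mathrm{ver}\circ\xi_1:\sigma),\qquad x_k=(\mathrm{ver}\circ\xi_{k+1}:0).
\]
These morphisms map to a common $\PP^N$ and pull $\OO(1)$ back to $\omega^a$, where $a=\kappa\mu$. We have $U(y)=\UU_1(\Qb)$, and there the last coordinate of $\bar y$ is zero. So \eqref{eq:root} gives $\bar y=\bar x_k^{p^k}$ on $\UU$.

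Finally, choose finitely many $\gamma_\alpha\in\GSp_{2h}(\Q_p)$ such that the sets $\gamma_\alpha^{-1}\UU$ cover $S_\infty$. Choose $e$ such that all of them induce morphisms $S_{m+e}\to S_m$. Put $m_0=e+1$, $y_\alpha=y\circ\gamma_\alpha$ and $x_{\alpha,k}=x_k\circ\gamma_\alpha$. Every point at finite level lifts to $S_\infty$, so (ii) and (iii) follow.
\end{proof}

\section{Cohomology of covers of $Z$}\label{sec:covers}

Let $Z$ be as in Theorem~\ref{thm:geom}. By Zariski's main theorem, $Z$ is open in a projective variety $X$ which is finite over $S$. Put $X_m=(X\times_SS_m)_{\mathrm{red}}$, let $\pi\colon X_m\to X$ be the projection, and let $\jmath\colon Z_m\to X_m$ be the inclusion of $\pi^{-1}(Z)$. Then $Z_m\to Z$ is a principal $G_m$-bundle, and $\omega$ is ample on $X_m$.

\subsection{Complexity in characteristic zero}

We first check that the complexity of a direct image depends on the weight of the coordinates, but not on the coordinates themselves.

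\begin{lem}\label{lem:charzero}
Suppose that $\omega^a$ is very ample on $S$. There is a constant $A$, depending only on $a$ and on $Z\subseteq X\to S$, such that
\[
c(\Phi_*\jmath_!M)\leq A\,|G_m|\rk M
\]
for every $m$, every local system $M$ of constant rank on $Z_m$, and every morphism $\Phi\colon X_m\to\PP^n$ with $\Phi^*\OO(1)\cong\omega^a$.
\end{lem}

\begin{proof}
We work over $\C$ and bound $\beta_j$. It vanishes for $j>\dim X$. Choose an algebraic Whitney stratification of $X_m$ in which $Z_m$ is a union of strata. Let $B\subseteq H^0(X_m,\omega^a)^j$ be the set of tuples whose restriction to every stratum is transverse to the zero section. It is open, because $X_m$ is compact and the stratification is Whitney. By Bertini's theorem it contains a general tuple from any base point free linear system. In particular it contains a dense Zariski open set, and so it is connected.

The zero sets $Y_\sigma$ of the tuples $\sigma\in B$ form a proper stratified submersion over $B$. By Thom's first isotopy lemma \cite[I.1.5]{GM}, the number $b(Y_\sigma,\jmath_!M)$ is independent of $\sigma\in B$.

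For a general tuple from the linear system defining $\Phi$, this number is $\beta_j(\Phi_*\jmath_!M)$. For a general tuple pulled back from $H^0(S,\omega^a)$, it is $b_c(Y\cap Z,\pi_*M)$, where $Y$ is the zero set in $X$. By the same isotopy argument on $X$, the homeomorphism type of the pair $(Y,Y-Z)$ does not depend on the general tuple. Fix a finite triangulation of this pair. Then $b_c(Y\cap Z,\pi_*M)$ is at most the number of simplices times the rank of $\pi_*M$, which is $|G_m|\rk M$.
\end{proof}

\subsection{The estimate}

\begin{proof}[Proof of Theorem~\ref{thm:geom}]
Put $R=\deg(Z'/Z)\rk L$, and take the data of Proposition~\ref{prop:roots}. The cohomology vanishes for $i>d$, and a triangulation of $(X,X-Z)$ bounds its dimension by a constant times $R$. So we may assume that $i\leq d$ and $m\geq m_0$. Put $k=m-m_0$ and $q=p^k$.

By hypothesis $Z'\to Z$ lifts to $Z_m$. The translates of one lift define a covering $Z'\times G_m\to Z_m$ of degree $\deg(Z'/Z)$. Let $M$ be the direct image under this covering of the pullback of $L$, and put $K=\jmath_!M[d]$. Then $M$ has rank $R$, the complex $K$ is semiperverse, and
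\begin{equation}\label{eq:count}
h^i(X_m,K)=|G_m|\dim H_c^{d+i}(Z';L).
\end{equation}

Let $\mathbf P=\prod_\alpha(\PP^N_O\times\PP^N_O)$, with projections denoted $x_\alpha$ and $y_\alpha$. The maps $x_{\alpha,k}$ and $y_\alpha$ of Proposition~\ref{prop:roots} define a morphism $\Theta$ from $X_m$ to the generic fibre of $\mathbf P$. Put $Q=\Psi\Theta_*K$. It has the same cohomology as $K$.

Let $W_\alpha$ be the open subset of the special fibre of $\mathbf P$ on which both $x_\alpha$ and $y_\alpha$ lie in $\A^N$. By property (d) of nearby cycles and Proposition~\ref{prop:roots}, the sets $W_\alpha$ cover the support of $Q$, and
\begin{equation}\label{eq:graph}
y_\alpha=x_\alpha^q\quad\text{on }W_\alpha\cap\operatorname{supp}Q .
\end{equation}
For a nonempty set $I$ of indices put $W_I=\bigcap_{\alpha\in I}W_\alpha$. The Mayer--Vietoris spectral sequence for compact supports gives
\begin{equation}\label{eq:mv}
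h^i(X_m,K)\leq\sum_Ih_c^{\,i+|I|-1}(W_I,Q).
\end{equation}

Fix $I$. Let $\sigma_I\colon\mathbf P\to\PP^{n_I}_O$ be the projection to the $2|I|$ factors indexed by $I$, followed by the Segre embedding. On the special fibre, $\sigma_I^{-1}(\A^{n_I})=W_I$. Put $\Phi_I=\sigma_I\Theta$ and
\[
Q_I=\sigma_{I*}Q=\Psi\,\Phi_{I*}K .
\]
Then $H_c^*(W_I,Q)=H_c^*(\A^{n_I},Q_I)$. Since $\Phi_I^*\OO(1)\cong\omega^{2a|I|}$ is ample, $\Phi_I$ is finite, and so $Q_I$ is semiperverse. By Proposition~\ref{prop:special} and Lemma~\ref{lem:charzero},
\[
c(Q_I)\leq c(\Phi_{I*}K)\leq A_I\,|G_m|\,R ,
\]
where $A_I$ is independent of $m$, $Z'$, $\ell$ and $L$.

The affine coordinates on $\A^{n_I}$ include $u=(x_\alpha)_{\alpha\in I}$ and $v=(y_\alpha)_{\alpha\in I}$, and on the Segre variety the remaining ones are monomials in these. Let $Y$ be the closed subset of the affine Segre variety where $v=u^q$. Then $u$ maps $Y$ isomorphically onto $\A^{N|I|}$. By \eqref{eq:graph}, the complex $Q_I|_{\A^{n_I}}$ is supported on $Y$. Theorem~\ref{thm:frob} now gives
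\[
h_c^{\,i+|I|-1}(W_I,Q)\leq2\cdot3^{n_I}n_I!\,A_I\;q^{-i}\,|G_m|\,R .
\]
The index set and the numbers $n_I$ do not depend on $m$. Insert this in \eqref{eq:mv}, use \eqref{eq:count} and divide by $|G_m|$. As $q^{-i}\leq p^{m_0d}p^{-mi}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compact}]
Choose distinct primes $p$ and $p'$ not dividing $\nu$. Let $Z_0$ correspond to the kernel of $\pi_1(Z)\to\mathrm{Sp}_{2h}(\Z/(pp')^m)$, with $m$ large. Every prime $\ell$ differs from one of $p$ and $p'$, so Theorem~\ref{thm:geom} gives the bound for $F=\F_\ell$ and $i>d$. Poincar\'e duality gives it for $i<d$. Betti numbers depend only on the characteristic of the field, and those over $\Q$ are at most those over $\F_\ell$.
\end{proof}

\section{Homology of subgroups of $\Gamma_g$}

In this section $\Gamma=\Gamma_g$ and $d=3g-3$, and $\TT$ is Teichm\"uller space. All subgroups $\Lambda$ have finite index, and $L$ denotes a finite-dimensional $\F_\ell[\Lambda]$-module.

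\subsection{Below the middle degree}

Given $p$, let $\nu=3$ if $p\neq3$ and $\nu=4$ if $p=3$. The group $\Gamma[\nu]$ acts freely on $\TT$, with quotient a smooth variety of dimension $d$. By Torelli's theorem, the period map $\TT/\Gamma[\nu]\to\mathscr A_g[\nu]$ is quasi-finite. Theorem~\ref{thm:geom} therefore gives a constant $C=C(g,p)$ such that, for $\Lambda\subseteq\Gamma[\nu p^m]$, $\ell\neq p$ and $i\geq0$,
\begin{equation}\label{eq:above}
\dim H_c^{d+i}(\TT/\Lambda;L)\leq C\,p^{-mi}[\Gamma:\Lambda]\dim L .
\end{equation}
Applying this to the dual of $L$ and using Poincar\'e duality, we get
\begin{equation}\label{eq:below}
\dim H^{d-i}(\Lambda;L)\leq C\,p^{-mi}[\Gamma:\Lambda]\dim L .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
As above, it suffices to treat $F=\F_\ell$. The subgroup $\Lambda'=\Lambda\cap\Gamma[\nu]$ is normal in $\Lambda$, of index $e\leq|\mathrm{Sp}_{2g}(\Z/\nu)|$. The Hochschild--Serre spectral sequence and the bar resolution of $\Lambda/\Lambda'$ give
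\[
b_i(\Lambda;\F_\ell)\leq\sum_{j\leq i}e^{\,i-j}\,b_j(\Lambda';\F_\ell).
\]
Now apply \eqref{eq:below} to $\Lambda'\subseteq\Gamma[\nu p^m]$.
\end{proof}

\subsection{The boundary}

To pass from \eqref{eq:above} to ordinary cohomology, we use Harvey's bordification $\overline\TT$ \cite{Hv}; see also \cite[\S5]{Iv2}. This is a manifold with corners with interior $\TT$, on which $\Gamma$ acts properly and cocompactly. Its closed boundary faces are contractible and are indexed by the simplices of the curve complex.

Let $\tau(\Lambda)$ be the least $t\geq1$ such that $\Lambda$ contains the $t$-th power of the Dehn twist $T_c$ about some essential simple closed curve $c$. The next lemma uses that curve stabilisers have infinite centre, which is also the mechanism of \cite{ABFG}.

\begin{lem}\label{lem:boundary}
There is a constant $C=C(g)$ such that, for $\Lambda\subseteq\Gamma[3]$ and all $\ell$, $L$ and $i$,
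\[
\dim H^i(\partial\overline\TT/\Lambda;L)\leq C\,\tau(\Lambda)^{-1}[\Gamma:\Lambda]\dim L .
\]
\end{lem}

\begin{proof}
An element of $\Gamma[3]$ which preserves a simplex of the curve complex fixes each of its vertices \cite[Theorem 1.2]{Iv1}. The covering of $\partial\overline\TT$ by its faces thus gives a spectral sequence converging to $H^*(\partial\overline\TT/\Lambda;L)$. Its $E_1$-term is the sum of the groups $H^j(\Lambda_\sigma;L)$ over the $\Lambda$-orbits of simplices $\sigma$, and only $j\leq2d$ occurs.

Let $\Delta=\Gamma[3]_\sigma$ and let $c$ be a vertex of $\sigma$. The group $\Delta$ is the fundamental group of a compact aspherical manifold with corners, and $t=T_c^3$ is central in it. Hence $\Delta/\langle t\rangle$ is of type $FP_\infty$ \cite[Proposition 2.7]{Bi}. The subgroup $\langle t\rangle\cap\Lambda$ has index $e\geq\tau(\Lambda)/3$ in $\langle t\rangle$, and the image $\overline\Lambda$ of $\Lambda_\sigma$ in $\Delta/\langle t\rangle$ has index $[\Delta:\Lambda_\sigma]/e$.

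The groups $H^0$ and $H^1$ of the infinite cyclic group $\langle t\rangle\cap\Lambda$ with coefficients in $L$ have dimension at most $\dim L$. Calculate the cohomology of $\overline\Lambda$ with a fixed free resolution of finite type for $\Delta/\langle t\rangle$. The Hochschild--Serre spectral sequence then gives
\[
\dim H^j(\Lambda_\sigma;L)\leq C'\,\tau(\Lambda)^{-1}[\Delta:\Lambda_\sigma]\dim L\qquad(j\leq2d).
\]
There are only finitely many $\Gamma[3]$-orbits of simplices, so $C'$ can be chosen to depend only on $g$. Finally, the sum of the indices $[\Gamma[3]_\sigma:\Lambda_\sigma]$ over the $\Lambda$-orbits in one $\Gamma[3]$-orbit is $[\Gamma[3]:\Lambda]$.
\end{proof}

\begin{thm}\label{thm:closed}
There is a constant $C=C(g)$ such that, for $m\geq2$, $\Lambda\subseteq\Gamma_g[6^m]$, every prime $\ell$, every $L$ and every $i\neq d$,
\[
\dim H^i(\Lambda;L)\leq C\bigl(2^{-m}+\tau(\Lambda)^{-1}\bigr)[\Gamma_g:\Lambda]\dim L .
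\]
\end{thm}

\begin{proof}
The group $\Lambda$ lies in both $\Gamma[3\cdot2^m]$ and $\Gamma[4\cdot3^m]$. So we can use \eqref{eq:above} and \eqref{eq:below} with $p=2$ if $\ell$ is odd, and with $p=3$ if $\ell=2$. For $i<d$ the claim is \eqref{eq:below}. For $i>d$ it follows from \eqref{eq:above}, Lemma~\ref{lem:boundary} and the exact sequence
\[
H_c^i(\TT/\Lambda;L)\to H^i(\Lambda;L)\to H^i(\partial\overline\TT/\Lambda;L).\qedhere
\]
\end{proof}

\section{The case of marked points}

The general case follows by induction on $n$, because we have allowed arbitrary coefficients. We use that the groups $\Gamma_g^n$ are residually finite \cite{Gs} and have finite index subgroups with finite classifying spaces \cite{Iv2}.

\begin{prop}\label{prop:marked}
For every $\delta>0$ there is a finite index subgroup $\Lambda_0\subseteq\Gamma_g^n$ such that
\[
\dim H^i(\Lambda;L)\leq\delta\,[\Gamma_g^n:\Lambda]\dim L
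\]
for all finite index $\Lambda\subseteq\Lambda_0$, all primes $\ell$, all finite-dimensional $\F_\ell[\Lambda]$-modules $L$ and all $i\neq3g-3+n$.
\end{prop}

\begin{proof}
Let $n=0$. Dehn twists have infinite order and fall into finitely many conjugacy classes. By residual finiteness there are normal subgroups of finite index with $\tau$ arbitrarily large. Intersect one of these with $\Gamma_g[6^m]$ for large $m$, and apply Theorem~\ref{thm:closed}.

For the inductive step, consider the Birman sequence
\[
1\to\Pi\to\Gamma_g^{n+1}\to\Gamma_g^n\to1 ,
\]
where $\Pi$ is the fundamental group of the $n$-punctured surface. For $\Lambda\subseteq\Gamma_g^{n+1}$, let $\overline\Lambda$ be its image, and put $e=[\Pi:\Pi\cap\Lambda]$ and $L_j=H^j(\Pi\cap\Lambda;L)$. Then
\[
[\Gamma_g^{n+1}:\Lambda]=e\,[\Gamma_g^n:\overline\Lambda].
\]
We have $L_j=0$ for $j>2$. The modules $L_0$ and $L_2$ have dimension at most $\dim L$, and $\dim L_1\leq(2g+n)\,e\dim L$.

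Choose $\Lambda_0$ such that $[\Pi:\Pi\cap\Lambda_0]$ is large, and such that $\overline\Lambda_0$ lies in a fixed subgroup with a finite classifying space and satisfies the proposition for $n$, with $\delta/(3(2g+n))$ in place of $\delta$. Let $\Lambda\subseteq\Lambda_0$. For $j=0,2$, counting cells bounds the dimension of $H^s(\overline\Lambda;L_j)$ by a fixed constant times $e^{-1}[\Gamma_g^{n+1}:\Lambda]\dim L$. By the choice of $\Lambda_0$, this is at most $\frac\delta3[\Gamma_g^{n+1}:\Lambda]\dim L$. For $j=1$ and $s\neq3g-3+n$, the same bound holds by induction. The Hochschild--Serre spectral sequence gives the claim for $n+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:marked} with $\delta/(2d)$ in place of $\delta$, and shrink $\Lambda_0$ so that it is torsion free. Taking $L=\F_\ell$, we get $b_i(\Lambda;F)\leq\delta[\Gamma:\Lambda]/(2d)$ for $i\neq d$ and every field $F$. The homology of $\Lambda$ vanishes above degree $2d$, and
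\[
\sum_i(-1)^ib_i(\Lambda;F)=[\Gamma:\Lambda]\,\chi(\Gamma).
\]
Hence $b_d(\Lambda;F)/[\Gamma:\Lambda]$ differs from $(-1)^d\chi(\Gamma)$ by at most $\delta$. This holds for suitable $\Lambda$ for every $\delta>0$, so $(-1)^d\chi(\Gamma)=|\chi(\Gamma)|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:int}]
The minimal number of generators of a finitely generated abelian group $A$ is $\max_\ell\dim A\otimes\F_\ell$. By the universal coefficient theorem, $H_i(\Lambda;\Z)\otimes\F_\ell$ injects into $H_i(\Lambda;\F_\ell)$, and the elements of order dividing $\ell$ in $H_d(\Lambda;\Z)$ form a quotient of $H_{d+1}(\Lambda;\F_\ell)$. The bounds of Theorem~\ref{thm:main} hold for all $\ell$ simultaneously.
\end{proof}

\end{document}
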